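\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\sys}{\mathcal S}
\newcommand{\nb}{\mathcal N}
\DeclareMathOperator{\cnf}{cnf}
\DeclareMathOperator{\lift}{lift}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\prt}{par}
\DeclareMathOperator{\suc}{succ}
\DeclareMathOperator{\nxt}{next}

\title{Supercritical Trade-offs for Height and Space\\ in Bounded-Depth Frege}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove supercritical size--height and size--space trade-offs for bounded-depth Frege. For all constants $d,c\ge1$ and $\varepsilon>0$ there are $\delta>0$ and $3$-CNF formulas of size $N$ that have depth-$d$ refutations of polynomial size $S$, but for which every depth-$d$ refutation of size at most $2^{N^\delta}$ has height at least $\max(N^c,S^{1-\varepsilon})$. A second family with polynomial-size refutations forces every such refutation to keep $N^c$ lines in memory. If size is not restricted, height and space $O(N)$ always suffice.

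Our starting point is hardness condensation for pebble games, as used by Berkholz and Nordstr\"om following Razborov. We recycle constraints as well as variables, and we use XOR substitution to carry bounds for the pebble game over to Frege systems of any fixed depth.
\end{abstract}

\section{Introduction}

A depth-$d$ Frege refutation derives a contradiction from the clauses of a CNF formula, using lines that are disjunctions of AND/OR formulas of depth at most $d$. Depth $0$ is resolution. In depth $1$ a typical step is
\[
\frac{\Gamma\vee(x\wedge y\wedge z)\qquad \Gamma\vee(\neg x\vee\neg y\vee\neg z)}{\Gamma}\,.
\]
Apart from size, two basic measures of a refutation are its \emph{height}, the length of a longest chain of inferences, and its \emph{space}, the number of lines that must be remembered simultaneously while checking it.

Neither measure is ever large when minimized by itself. Branching on all $n$ variables of an unsatisfiable formula gives a resolution refutation with height and space $n+O(1)$ \cite{ET01}. This refutation has exponential size, however. A trade-off is called \emph{supercritical} if keeping one measure small pushes another one above its worst-case bound. Razborov \cite{Raz16} called for more examples of this phenomenon, and they have since been found for several weak proof systems. Here we settle whether it occurs in bounded-depth Frege.

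\subsection{Height}

Height measures how far a proof can be parallelized. A refutation of size $S$ has height at most $S$. Our first result is that this trivial bound can be nearly tight, even when $S$ is an arbitrarily large polynomial in the formula size and an exponential increase in size is permitted.

\begin{theorem}\label{thm:height}
For all integers $d,c\ge1$ and every $\varepsilon>0$ there are $\delta>0$ and an infinite family of $3$-CNF formulas with the following property. A formula of size $N$ in the family has a depth-$d$ refutation of size $S=N^{O(1)}$, but every depth-$d$ refutation of it of size at most $2^{N^\delta}$ has height at least $\max(N^c,S^{1-\varepsilon})$.
\end{theorem}

The lower bound remains true if an extra bottom level of gates of fan-in $N^\delta$ is allowed. A full extra level cannot be allowed, since it makes it possible to balance proofs \cite{Kra94,BB05}.

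\subsection{Space}

Our second result is an exponential size lower bound for refutations in any fixed polynomial space.

\begin{theorem}\label{thm:space}
For all integers $d,c\ge1$ there are $\delta>0$ and an infinite family of $3$-CNF formulas with the following property. A formula of size $N$ in the family has a depth-$d$ refutation of size $N^{O(1)}$, but every depth-$d$ refutation of it of size at most $2^{N^\delta}$ has space at least $N^c$.
\end{theorem}

Each line counts as one unit of space, however long it is, so the bound also holds for the number of symbols in memory. Both trade-offs scale beyond the polynomial range.

\begin{theorem}\label{thm:range}
For every $d\ge1$ there is a constant $a$ such that for all integers $t\ge a$ and $1\le r\le t$ there are $3$-CNF formulas $F$ and $F'$ of size between $t$ and $t^a$ for which the following holds. Both have depth-$d$ refutations of size at most $t^{ar}$. Every depth-$d$ refutation of size at most $2^t$ has height at least $t^r$ in the case of $F$, and space at least $t^r$ in the case of $F'$.
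\end{theorem}

For $r=\lceil\sqrt t\rceil$, for instance, the smallest refutations have exponential height and exponential space, respectively.

\subsection{Previous Trade-offs}

Beame, Beck, and Impagliazzo \cite{BBI16} proved the first size--space trade-offs for superlinear space in resolution, and Beck, Nordstr\"om, and Tang \cite{BNT13} extended them to polynomial calculus. The blow-up in size in these results is at most quasi-polynomial. Razborov \cite{Raz16} introduced hardness condensation in proof complexity to trade width against tree-like size. Berkholz and Nordstr\"om turned it into a method for pebble games \cite{BN16} and also applied it to width versus space \cite{BN20}.

Fleming, Pitassi, and Robere \cite{FPR22} obtained size--height trade-offs for resolution, $k$-DNF resolution, and cutting planes that are supercritical in the number of variables; see also Buss and Thapen \cite{BT24}. Closest to Theorem~\ref{thm:height} are two papers in which the height exceeds the size of the formula, for resolution and cutting planes. De Rezende et al.\ \cite{RFJNP24} start from proofs of polynomial size and get a polynomial blow-up. G\"o\"os et al.\ \cite{GMRS24} get an exponential blow-up, starting from proofs of quasi-polynomial size. Itsykson and Knop \cite{IK26} treat resolution over parities.

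For bounded-depth Frege, tree-like and general proofs have been separated using formulas whose depth grows with $d$ \cite{Kra94,BB05}. There are also trade-offs between the size and the number of lines for Tseitin formulas on grids \cite{PRT21,HR25}, which have no short bounded-depth refutations at all. We know of no earlier supercritical trade-off for height or space in depth-$d$ Frege for any $d\ge1$.

\subsection{Discussion of Techniques}

Berkholz and Nordstr\"om \cite{BN16} take a formula on which the pebble game lasts for many rounds and substitute XORs of variables recycled from a small pool. Player~2 survives the recycling by keeping track of a small closure of the position, outside of which she always finds a fresh variable. We use the two parts of this method, recycling and XOR substitution, in separate steps.

The first step is condensation. In \cite{BN16} the number of constraints does not decrease. This is a problem for us, since our second step spends new variables on every constraint. We therefore recycle the constraints too, by folding a counter with $H^L$ values onto a pool of size polynomial in $H$, $L$, and the number of pebbles. The argument by closure and freshness is retained, but pool elements are selected by pointers and not by a fixed expander. Recycling through pointers appears in \cite{BT24}, and nested reuse of one region of a formula in \cite{GMRS24}. For space we instead use an XOR-substituted path principle, whose parities are compared in the manner of the grid formulas in \cite{BBI16}.

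The second step lifts the pebble game to depth $d$. Following Kraj\'{\i}\v{c}ek \cite{Kra94}, we would like to replace each literal by a statement of the form ``this matrix has a row of ones.'' The result is not a CNF formula, and adding witnesses to make it one would reveal the value of the statement. We prevent this by substituting a long XOR for every witness. The XOR is evaluated through a chain of shifted copies of the matrix, similar to the chains in coloured local search and game induction \cite{KST07,ST11}.

For these formulas we prove a switching lemma \cite{Has86}, in the version for many DNFs at once \cite{IMP12,Has14}. It uses random projections as in \cite{RST15} and a probabilistic form of Razborov's encoding argument \cite{Raz95}. A weaker ``fixing lemma'' for coloured local search is due to Pudl\'ak and Thapen \cite{PT19}. We then apply the evaluation method of \cite{PBI93,KPW95} and, for space, a binary search through the refutation as in \cite{HN12}.

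\subsection{Outline of This Paper}

Section~\ref{sec:prelim} defines the proof system and the game. Section~\ref{sec:main} states three technical lemmas and deduces the theorems from them. The two lemmas about the game are proven in Sections~\ref{sec:condense} and~\ref{sec:layers}, and the lifting lemma in Sections~\ref{sec:lift}--\ref{sec:eval}. Section~\ref{sec:conclusion} lists some open questions.

\section{From Constraint Systems to CNF Formulas}\label{sec:prelim}

\emph{Formulas} are built from literals by forming $\bigvee\Phi$ and $\bigwedge\Phi$ for finite non-empty sets $\Phi$ of formulas, and $\neg\varphi$ is the De Morgan dual of $\varphi$. Literals have depth $0$ and each connective adds $1$. A \emph{part} of $\bigvee\Phi$ is a member of $\Phi$ or a formula $\bigvee\Psi$ with $\Psi\subseteq\Phi$. Parts of conjunctions are defined dually.

A \emph{line} is a finite set of formulas, read as their disjunction. A \emph{refutation} of a CNF formula $F$ is a sequence of lines ending with the empty line, in which each line is a clause of $F$, an axiom $\{\varphi,\neg\varphi\}$, or follows from earlier lines by one of these rules:
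\begin{itemize}[itemsep=0pt]
\item \emph{Weakening:} from $\Gamma$ infer any superset of $\Gamma$.
\item \emph{Cut:} from $\Gamma\cup\{\varphi\}$ and $\Gamma\cup\{\neg\varphi\}$ infer $\Gamma$.
\item \emph{$\vee$-introduction:} from $\Gamma\cup\Lambda$ infer $\Gamma\cup\{\bigvee\Phi\}$, if $\Lambda$ consists of parts of $\bigvee\Phi$.
\item \emph{$\wedge$-introduction:} from any number of lines $\Gamma\cup\{\psi_i\}$ infer $\Gamma\cup\{\bigwedge\Phi\}$, if the $\psi_i$ are parts of $\bigwedge\Phi$ and every member of $\Phi$ is some $\psi_i$ or a conjunct of some $\psi_i$.
\end{itemize}
Conjunctions can thus be built in one step, which saves height, or gradually, which saves space. Our upper bounds only use \emph{basic} refutations, in which all parts are members of $\Phi$. These form the usual Tait calculus.

A refutation has depth $d$ if all its formulas have depth at most $d$. Its \emph{size} is the number of symbols in conclusion and premises, summed over all steps. Its \emph{height} is the length of a longest path in its inference graph. The \emph{memory} $M_i$ consists of line $i$ and those earlier lines that are premises of a line after $i$, with $M_0=\emptyset$. The \emph{space} is $\max_i|M_i|$. A line may be derived more than once.

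Our lower bounds hold for a more liberal notion of depth. The \emph{$t$-depth} of a formula is $0$ if it contains at most $t$ variables. Otherwise it is $1$ plus the largest $t$-depth of an immediate subformula.

A \emph{constraint system} $\sys$ consists of variables with finite domains and a set of \emph{nogoods}, which are forbidden assignments to between one and six variables. Its size $|\sys|$ is the sum of the domain sizes plus the number of nogoods. A $3$-CNF formula is a constraint system with one nogood per clause. Decision trees over $\sys$ query variables and branch on their values. We identify a branch with a partial assignment, and a tree \emph{finds a nogood} if the branch it follows contains one.

We use the game of \cite{AD08,BN16}, with arbitrary domains. A \emph{position} is a partial assignment, initially empty. In each round of the \emph{$w$-pebble game}, Player~1 shrinks the position to fewer than $w$ variables and asks for an unassigned variable, and Player~2 chooses its value. Player~1 wins when the position contains a nogood. He wins \emph{with $P$ positions} if he has a winning strategy given by an acyclic graph with at most $P$ nodes, each labelled by a position.

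The \emph{direct encoding} of $\sys$ has Boolean variables $[X{=}a]$, a clause $\bigvee_a[X{=}a]$ for each variable $X$, and a clause $\bigvee_{X\in\dom\beta}\neg[X{=}\beta(X)]$ for each nogood $\beta$. We obtain $\cnf(\sys)$ from it in two steps. First, each clause $\ell_1\vee\dots\vee\ell_q$ is replaced by
\[
\neg e_1\vee\ell_1,\qquad \neg e_i\vee e_{i-1}\vee\ell_i\quad(1<i\le q),\qquad e_q
\]
with new variables $e_i$. Second, every occurrence of $[X{=}a]$ is replaced by a new copy, and $[X{=}a]$ and its copies are joined by a path of equivalences. The result has size $O(|\sys|)$ and is \emph{sparse}: it is a $3$-CNF formula without tautological clauses in which every variable occurs in at most five clauses.

A \emph{local map} $\xi\colon\sys\to\sys'$ sends total assignments of $\sys$ to total assignments of $\sys'$, subject to two conditions. Each variable of $\xi(\alpha)$ depends on at most six variables of $\alpha$. For each nogood $\beta$ of $\sys'$ there is a set of at most six variables on which $\alpha$ contains a nogood whenever $\xi(\alpha)\supseteq\beta$.

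\begin{lemma}\label{lem:cnf}
Let $\sys$ be a constraint system.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item The direct encoding has a resolution derivation from $\cnf(\sys)$ of size $|\sys|^{O(1)}$.
\item If Player~1 wins the $w$-pebble game with $P$ positions, then $\cnf(\sys)$ has a resolution refutation of size $P|\sys|^{O(1)}$ whose clauses have width $w+O(1)$.
\item There is a local map $\sys\to\cnf(\sys)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Resolving along the equivalences undoes the second step in constant width, and resolving on the $e_i$ undoes the first. This proves (a).

For (b), derive for each position of the strategy, in reverse topological order, the clause that forbids it. At a winning position this is a weakening of a nogood clause. If Player~1 asks for $X$, we have clauses $C\vee\neg[X{=}a]$ for all $a$, where $C$ forbids the part of the position that he keeps. From these we derive $C\vee\neg e_1,C\vee\neg e_2,\dots$ for the variables $e_i$ of the clause $\bigvee_a[X{=}a]$, and then $C$.

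For (c), give $[X{=}a]$ and its copies their intended values, and give $e_i$ the value of $\ell_1\vee\dots\vee\ell_i$. The only clause that can fail is the unit clause $e_q$ of a nogood contained in $\alpha$.
\end{proof}

\section{Technical Lemmas and Proofs of Main Theorems}\label{sec:main}

The first lemma provides small systems on which the game is very long, even with many more pebbles than Player~1 needs to win.

\begin{lemma}[Hardness condensation lemma]\label{lem:condense}
For all integers $H\ge2$ and $L,w\ge1$ there is a constraint system $\sys$ of size $O(L(Hw)^4)$ on which Player~1
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item wins the $(3L+1)$-pebble game with $H^L(3w)^{2L}|\sys|^{O(1)}$ positions, but
\item needs at least $H^L$ rounds to win the $w$-pebble game.
\end{enumerate}
\end{lemma}

For space we need a different kind of hardness. Informally, a few additional variables should either be inconsistent with the position or amount to very little progress.

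\begin{definition}
An \emph{$(r,n)$-measure} for $\sys$ is a function $\mu$ from partial assignments to $\mathbb N\cup\{\infty\}$ with these properties:
\begin{enumerate}[label=(M\arabic*),itemsep=0pt]
\item $\mu$ is monotone under inclusion, $\mu(\emptyset)\le1$, and $\mu(\beta)=\infty$ if $\beta$ contains a nogood.
\item If $\mu(\beta)<n$, then every variable $X\notin\dom\beta$ has a value $a$ with $\mu(\beta\cup\{X\mapsto a\})\le\mu(\beta)+2$.
\item If $\mu(\beta)<n$, then there is $\beta^+\supseteq\beta$ with $\mu(\beta^+)=\mu(\beta)$ such that every extension of $\beta^+$ by at most $r$ variables has measure either $\infty$ or at most $\mu(\beta)+2r$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:layers}
For all integers $r,n\ge1$ there is a constraint system of size $O(rn^3)$ that has an $(r,n)$-measure and on which Player~1 wins the $(3r+3)$-pebble game with $n^32^{O(r)}$ positions.
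\end{lemma}

The third lemma transfers both kinds of hardness. It is essential that its upper and lower bounds refer to the same depth.

\begin{lemma}[Lifting lemma]\label{lem:lifting}
For every $d$ there is an integer $\gamma$ such that the following holds. Let $\sys$ be an unsatisfiable constraint system, let $t\ge3$, and let $m\ge t^\gamma$ be a power of two. Then there is a $3$-CNF formula $F$ of size between $m$ and $|\sys|m^\gamma$ with these properties:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item If Player~1 wins the $w$-pebble game on $\sys$ with $P$ positions, then $F$ has a depth-$d$ refutation of size at most $P(|\sys|m^w)^\gamma$.
\item If $F$ has a refutation of $t$-depth $d$, size at most $2^t$, and height $h$, then Player~1 wins the $\gamma t$-pebble game on $\sys$ within $\gamma t(h+1)$ rounds.
\item If $F$ has a refutation of $t$-depth $d$, size at most $2^t$, and space at most $m^r$ for an integer $1\le r\le t$, then $\sys$ has no $(\gamma r,\gamma^2t^2)$-measure.
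\end{enumerate}
\end{lemma}

We now derive the theorems. In these proofs $t$ is large and $m$ is the least power of two with $m\ge t^\gamma$.

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Let $H\ge t$ and $2\le L\le t+2$. Apply Lemma~\ref{lem:condense} with $w=\gamma t$, and then Lemma~\ref{lem:lifting}. For a constant $a_0$ depending only on $d$, we get a formula of size $N$ with a depth-$d$ refutation of size $S$, where
\begin{equation}\label{eq:sizes}
t\le N\le H^{a_0}\qquad\text{and}\qquad S\le H^{L+a_0}\,t^{a_0L}.
\end{equation}
The height $h$ of a depth-$d$ refutation of size at most $2^t$ satisfies $\gamma t(h+1)\ge H^L$. For $t\ge2\gamma$ this gives
\begin{equation}\label{eq:height}
h\ge H^{L-2}.
\end{equation}
Put $H=t^b$, and choose the constants $L$ and $b$ so large that $L-2\ge a_0c$ and $L-2\ge(1-\varepsilon)(L+a_0+a_0L/b)$. Then $S=N^{O(1)}$ and $h\ge\max(N^c,S^{1-\varepsilon})$. The theorem follows with $\delta=1/(a_0b)$.
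\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:space} and~\ref{thm:range}]
For $F$, set $H=t$ and $L=r+2$ in \eqref{eq:sizes} and \eqref{eq:height}. For $F'$, apply Lemma~\ref{lem:layers} with parameters $\gamma r$ and $\gamma^2t^2$, and then Lemma~\ref{lem:lifting}. The formula has size $t^{O(1)}$ and a depth-$d$ refutation of size $t^{O(r)}$. By part (c), every depth-$d$ refutation of size at most $2^t$ has space greater than $m^r\ge t^r$. This proves Theorem~\ref{thm:range}, and we may take $a$ to be an integer. Theorem~\ref{thm:space} is the case $r=ac$, with $\delta=1/a$.
\end{proof}

\section{Hardness Condensation}\label{sec:condense}

In this section we prove Lemma~\ref{lem:condense}. Think of the numbers below $H^L$ as the leaves of a complete $H$-ary tree, and of the false claim that every leaf has a successor. We represent the nodes of the tree by elements of a small pool. Adding one to a number involves only two adjacent levels at a time, so the constraints can be stated once for the pool and reused throughout the tree.

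Let $W=2w+1$. The pool consists of a \emph{root} on level $0$ and \emph{nodes} $(i,j,a)$ with \emph{level} $i\in[L]$, \emph{digit} $j\in\{0,\dots,H-1\}$, and \emph{copy number} $a\in[W]$. A node $u'$ is a \emph{candidate} for $u$ if it is on the same level and its digit is one larger modulo $H$. The root has no candidates. For every node $u$ there are the following variables:
\begin{itemize}[itemsep=0pt]
\item $\prt(u)$, whose value is $\bot$ or an element on the preceding level;
\item $\suc(u,u')\in\{0,1\}$, for each candidate $u'$;
\item $\nxt(u)$, ranging over the candidates, if $u$ is on level $L$.
\end{itemize}
We call $u$ \emph{active} if $\prt(u)\ne\bot$. A \emph{chain} is a sequence $u_1,\dots,u_L$ with $\prt(u_i)=u_{i-1}$, where $u_0$ is the root. Its \emph{value} is the number with these digits in base $H$, most significant first. The constraints are:
\begin{enumerate}[label=(C\arabic*),itemsep=0pt]
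\item The nodes $(1,0,1),\dots,(L,0,1)$ form a chain, called the initial chain.
\item If $u$ is active and $\nxt(u)=u'$, then $\suc(u,u')=1$.
\item Suppose $\suc(u,u')=1$, $\prt(u)=q\ne\bot$, and $\prt(u')=q'$. If the digit of $u$ is below $H-1$, then $q'=q$. Otherwise $q'$ is a candidate for $q$ and $\suc(q,q')=1$.
\end{enumerate}
These are expressed by $O(L(HW)^4)$ nogoods of at most four variables each.

\begin{proof}[Proof of Lemma~\ref{lem:condense}]
For (a), Player~1 first asks for the initial chain. Suppose he holds a chain $u_1,\dots,u_L$ of value $\tau$. He asks for $u'_L=\nxt(u_L)$ and for $\suc(u_L,u'_L)$, which must be $1$.

Whenever he has learned $\suc(u_i,u'_i)=1$, he asks for $u'_{i-1}=\prt(u'_i)$. If the digit of $u_i$ is below $H-1$, then by (C3) the sequence $u_1,\dots,u_{i-1},u'_i,\dots,u'_L$ is a chain of value $\tau+1$, and he forgets everything else. Otherwise $u'_{i-1}$ must be a candidate for $u_{i-1}$. He then asks for $\suc(u_{i-1},u'_{i-1})$, which must be $1$, and continues on level $i-1$. When $\tau=H^L-1$ he wins, since the root has no candidates.

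He uses at most $3L+1$ pebbles. A position that he has not yet won is determined by $\tau$, at most $2L$ copy numbers, and one of $O(L)$ steps, and it has at most $|\sys|$ successors. This gives the stated number of positions.

For (b), Player~2 maintains an extension of the position that is \emph{closed} on a set $U$ of nodes. By this we mean:
\begin{itemize}[itemsep=0pt]
\item $U$ contains the initial chain, and $\prt(u)$ is assigned for all $u\in U$, with value $\bot$, the root, or an active node of $U$;
\item $\suc(u,u')$ is assigned whenever $u,u'\in U$, and some pointers $\nxt(u)=u'$ with $u,u'\in U$ are assigned;
\item nothing else is assigned, and no nogood is contained in the assignment.
\end{itemize}
She also ensures that after $i$ rounds all chains in this extension have value at most $i$. She starts with the initial chain.

After the deletions of Player~1, she shrinks $U$ to the initial chain, the nodes mentioned by the position, and their ancestors, and she drops all assignments mentioning other nodes. The extension remains closed. Each assigned variable, together with its value, mentions at most two nodes. Hence $U$ now has fewer than $2w$ nodes on each level, and there is a fresh node for every level and digit.

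She next adds the nodes of the queried variable to $U$ as inactive nodes, if they are not already there. New $\suc$ variables get the value $0$ unless stated otherwise. This determines her answer except when the query is an unassigned $\nxt(u)$. If $u$ is inactive, she points to a fresh inactive node.

If $u$ is active, it ends a chain $u_1,\dots,u_L$ of some value $\tau$. Assume $\tau<H^L-1$, and let $i$ be the largest level whose digit is below $H-1$. She picks fresh nodes $u'_i,\dots,u'_L$ with the corresponding digits of $\tau+1$ and sets
\[
\prt(u'_i)=u_{i-1},\quad \prt(u'_l)=u'_{l-1}\ \ (l>i),\quad \suc(u_l,u'_l)=1\ \ (l\ge i),\quad \nxt(u)=u'_L.
\]
An instance of (C2) or (C3) triggered by an old $\nxt$ or $\suc$ value involves only old variables, because the extension was closed. The instances triggered by new values hold by construction. The only new chain has value $\tau+1$. She therefore survives $H^L-1$ rounds.
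\end{proof}

\section{XOR Substitution over Layered Graphs}\label{sec:layers}

We turn to Lemma~\ref{lem:layers}. Take layers $0,\dots,n$ of $n$ vertices each, with a distinguished \emph{start} vertex in layer $0$. Every vertex $v$ outside layer $n$ has a pointer variable $p_v$ ranging over the next layer. The underlying principle says that each vertex has the same bit as the vertex it points to, that the start has bit $1$, and that the last layer has bit $0$.

We replace the bit of $v$ by $x_{v,1}\oplus\dots\oplus x_{v,r+1}$ and call $v$ \emph{odd} if this is $1$. Two parities are compared without computing either of them. For $v,v'$ in consecutive layers we add Boolean \emph{carries} $e_{v,v',i}$ for $i\in[r]$, put $e_{v,v',0}=e_{v,v',r+1}=0$, and require
\begin{equation}\label{eq:carry}
p_v=v'\ \Longrightarrow\ x_{v,i}\oplus x_{v',i}=e_{v,v',i-1}\oplus e_{v,v',i}\qquad(i\in[r+1]).
\end{equation}
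Unary constraints fix the vector $x_v$ to $(1,0,\dots,0)$ at the start and to zero in layer $n$. The system has size $O(rn^3)$.

\begin{proof}[Proof of Lemma~\ref{lem:layers}]
Player~1 holds $x_v$ for an odd vertex $v$, beginning with the start. He asks for $v'=p_v$, the carries of $(v,v')$, and $x_{v'}$. Summing \eqref{eq:carry} over $i$ shows that $v'$ is odd unless he has won. He wins at the latest in layer $n$, with $3r+3$ pebbles and $n^32^{O(r)}$ positions.

Call an assignment \emph{closed} on a vertex set $U$ containing the start if it assigns all bits and carries within $U$, some pointers from $U$ to $U$, and nothing else, and contains no nogood. Its \emph{cost} is the least integer that is at least $|U|$ and exceeds the layer of every odd vertex. Let $\mu(\beta)$ be the minimum cost of a closed extension of $\beta$, or $\infty$ if there is none. Property (M1) is immediate. Now suppose $\mu(\beta)<n$, and let $\beta^+$ be an optimal closed extension, on the set $U$.

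For (M2), add the at most two vertices of the queried variable to $U$, setting new bits and carries to zero. This settles every query except an unassigned pointer $p_v$. In that case pick $v'\notin U$ in the next layer, which is possible since $\mu(\beta)<n$. Let $x_{v'}$ be $(1,0,\dots,0)$ if $v$ is odd and zero otherwise, and choose the new carries to satisfy \eqref{eq:carry}. If $v$ is odd, its layer is at most $n-2$, so $v'$ is not in the last layer. In all cases the cost rises by at most $2$.

For (M3), let $\beta'$ extend $\beta^+$ by at most $r$ variables, and suppose that $\beta'$ has a closed extension. Restrict this extension to the set $U'$ of vertices mentioned by $\beta'$, and keep only the pointers in $\beta'$. The result is closed, and $|U'|\le|U|+2r$. View the pointers as undirected edges. Parity is constant on each connected component.

There is a coordinate $i\in[r+1]$ such that none of the new variables of $\beta'$ has the form $x_{v,i}$. Flip $x_{v,i}$ throughout every odd component disjoint from $U$. This preserves $\beta'$ and \eqref{eq:carry}. It also preserves the unary constraints, since such a component contains neither the start nor a vertex of the last layer.

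Every remaining odd vertex is connected to an odd vertex of $U$. A shortest such path uses only new pointers, and so has length at most $r$. The cost is therefore at most $\mu(\beta)+2r$.
\end{proof}

\section{XOR Substitution for Witnesses}\label{sec:lift}

We now begin the proof of the lifting lemma. Let $F$ be sparse, let $m\ge4$ be a power of two, and let $Z=\{0,1\}^{\log m}$.

Define a graph whose \emph{vertices} are the clauses of $F$ together with two copies of $x\vee\neg x$ for each variable $x$. Two distinct vertices are adjacent if they contain complementary literals. The degree is at most $\Delta=18$. The \emph{rows} of a vertex $v$ are the elements $(v,y)$ with $y\in Z$. We label them by the literals of $v$ so that each literal labels at least $m/4$ rows. Order the endpoints of each edge. A \emph{pair} of the edge $(v,v')$ is a tuple $p=(\rho,\rho')$ of rows of $v$ and $v'$ with complementary labels.

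\begin{definition}[Lifted system]
The system $\lift(F)$ has Boolean variables called \emph{entries} and vector-valued variables called \emph{shares}.

A vertex $v$ has entries $R_{v,j}(y,z)$ for $0\le j\le m$ and $y,z\in Z$, and shares $a_{v,j},b_{v,j}(y)\in Z$ for $j\in[m]$ and $y\in Z$. Its constraints are
\begin{equation}\label{eq:vertex}
R_{v,m}(0,z)=1,\qquad R_{v,j}\bigl(y\oplus a_{v,j},\,z\oplus b_{v,j}(y)\bigr)\Longrightarrow R_{v,j-1}(y,z).
\end{equation}
For a row $\rho=(v,y)$ we write $R(\rho,z)=R_{v,0}(y,z)$.

A pair $p=(\rho,\rho')$ has entries $Q_{p,j}(x)$ for $j\in[m]$ and $x\in\{0,1\}\times Z$, and shares $c_{p,j}\in\{0,1\}\times Z$ for $j\in[m]$. With the abbreviations $Q_{p,0}(0,z)=\neg R(\rho,z)$ and $Q_{p,0}(1,z)=\neg R(\rho',z)$, its constraints are
\begin{equation}\label{eq:pair}
Q_{p,m}(0)=1,\qquad Q_{p,j}(x\oplus c_{p,j})\Longrightarrow Q_{p,j-1}(x).
\end{equation}
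The variables of a vertex are \emph{owned} by that vertex, and those of a pair by both endpoints of its edge.
\end{definition}

Each implication is expressed by nogoods with at most four variables, one for each value of its shares. The size is $O(|F|m^5)$.

Constraint \eqref{eq:vertex} implies that the row $a_{v,1}\oplus\dots\oplus a_{v,m}$ of $v$ consists of ones. Constraint \eqref{eq:pair} implies that the two rows of $p$ have a zero at position $c_{p,1}\oplus\dots\oplus c_{p,m}$. The rows of ones thus select a literal from every clause, and never two complementary literals.

The formula of Lemma~\ref{lem:lifting} is $F_{d+1}$, where
\[
F_0=\cnf(\sys),\qquad F_{i+1}=\cnf(\lift(F_i)).
\]
It has the required size. There are $d+1$ lifts, but the next lemma shows that the first one costs no depth if the refutation is narrow.

\begin{lemma}\label{lem:upper}
Let $F$ be sparse and let $G$ be the direct encoding of $\lift(F)$.
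\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item If $F$ has a resolution refutation of size $S$ and width $w$, then $G$ has a resolution refutation of size $Sm^{O(w)}$.
\item If $F$ has a basic depth-$i$ refutation of size $S$, then $G$ has a basic depth-$(i+1)$ refutation of size $Sm^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify an entry $X$ with $[X{=}1]$. Resolving with $[X{=}0]\vee[X{=}1]$ turns $\neg[X{=}0]$ into $X$, so the implications above are available as ordinary clauses. For a row $\rho$, let $K_\rho$ be the clause $\{\neg R(\rho,z):z\in Z\}$. We use two derivations, each consisting of $m^{O(1)}$ weakenings and cuts on literals.

\emph{(D1) For a pair $p=(\rho,\rho')$ we can derive $K_\rho\cup K_{\rho'}$.} We derive the clauses $E_j=\{Q_{p,j}(x):x\in\{0,1\}\times Z\}$ for $j=m,\dots,0$. The clause $E_m$ is a weakening of a unit clause. For each value $c$, resolving $E_j$ with \eqref{eq:pair} gives $E_{j-1}\cup\{\neg[c_{p,j}{=}c]\}$. Resolving these clauses with $\bigvee_c[c_{p,j}{=}c]$ gives $E_{j-1}$. Finally, $E_0=K_\rho\cup K_{\rho'}$.

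\emph{(D2) From the lines $\Gamma\cup K_\rho$ for all rows $\rho$ of a vertex $v$ we can derive $\Gamma$.} Let $K_j(y)=\{\neg R_{v,j}(y,z):z\in Z\}$. We derive all lines $\Gamma\cup K_j(y)$ by induction on $j$. Given $y$, $a$, and $b$, resolve $\Gamma\cup K_{j-1}(y\oplus a)$ with \eqref{eq:vertex} to get
\[
\Gamma\cup K_j(y)\cup\{\neg[a_{v,j}{=}a],\ \neg[b_{v,j}(y\oplus a){=}b]\}.
\]
Then eliminate $b$, and after that $a$. In the end, resolve $\Gamma\cup K_m(0)$ with the unit clauses.

For (a), let $v_x$ be one of the copies of $x\vee\neg x$. For each clause $C$ of the refutation we derive all clauses $\bigcup_{\ell\in C}K_{\rho(\ell)}$, where $\rho(\ell)$ is a row labelled $\neg\ell$ of the vertex $v_x$ for the variable $x$ of $\ell$. There are at most $m^w$ of these. If $C\in F$, every row of the vertex $C$ forms a pair with some $\rho(\ell)$, and we use (D1) followed by (D2). If $C$ is obtained by resolving on $x$, the clauses derived for the two premises supply, after weakening, the hypotheses of (D2) for $v_x$. Weakening is immediate, and an axiom $x\vee\neg x$ is treated like a clause of $F$ by using the other copy.

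For (b), let $A_\rho=\bigwedge_zR(\rho,z)$, and let $P_\ell$ be the set of all $A_\rho$ with $\rho$ labelled $\ell$. Then $|P_\ell|=O(m)$. The line $\{A_\rho\}\cup K_\rho$ follows from axioms by weakening and $\wedge$-introduction. So (D2) yields $\bigcup_{\ell\in v}P_\ell$ for every vertex $v$.

We can also derive $\{\neg A_\rho,\neg A_{\rho'}\}$ whenever the labels of $\rho$ and $\rho'$ are complementary. By $\vee$-introduction it suffices to derive $K_\rho\cup K_{\rho'}$. For rows of distinct vertices this is (D1). If both rows belong to one copy of $x\vee\neg x$, every row of the other copy forms a pair with one of them, and we use (D1) and (D2). Consequently, by $O(m^2)$ cuts,
\begin{equation}\label{eq:dual}
\text{from }\Gamma\cup P_\ell\text{ we can derive }\Gamma\cup\{\neg A\}\text{ for all }A\in P_{\neg\ell}.
\end{equation}

We now translate the refutation. For a formula $\varphi$ that is not a literal, put $P_\varphi=\{\varphi^*\}$, where
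\[
\Bigl(\bigvee\Phi\Bigr)^*=\bigvee\bigcup_{\psi\in\Phi}P_\psi\qquad\text{and}\qquad(\neg\varphi)^*=\neg(\varphi^*).
\]
Replace each line $\Gamma$ by $\bigcup_{\varphi\in\Gamma}P_\varphi$. This adds one to the depth. Clauses of $F$ and axioms for literals were derived above. Other axioms, weakenings, $\vee$-introductions, and cuts on non-literals translate to steps of the same kind. For a cut on a literal, apply \eqref{eq:dual} to one premise and cut the results against the other. For a $\wedge$-introduction, apply \eqref{eq:dual} to each premise that introduces a literal, and then use one $\wedge$-introduction. The size of each step grows by a factor $m^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lifting}(a)]
Start with Lemma~\ref{lem:cnf}(b). Apply Lemma~\ref{lem:upper}(a) once and Lemma~\ref{lem:upper}(b) $d$ times, following each application by Lemma~\ref{lem:cnf}(a).
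\end{proof}

\section{A Switching Lemma}\label{sec:switch}

We define a random local map from a sparse formula $F$ to $\lift(F)$ and show that it simplifies DNFs. The idea is as follows. Every row gets a single zero at a random position. When a clause selects a literal, the zero of one random row with that label turns into a one. In every XOR, only the share at one random step depends on the selection. A term that is sensitive to the selection must then have guessed a row, a position in a row, or a step, and each guess succeeds with probability $O(1/m)$.

\subsection{The Random Map}

A \emph{seed} $\omega$ consists of the following independent uniform choices.
\begin{itemize}[itemsep=0pt]
\item For each vertex $v$: one \emph{live} row among the rows of each label, a \emph{seam} $\sigma_v\in[m]$, \emph{marks} $\zeta_{v,j}(y)\in Z$ for $0\le j\le m$ and $y\in Z$, and \emph{offsets} $o_{v,j}\in Z$ for $0<j<m$.
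\item For each edge $e$: a seam $\sigma_e\in[m]$, and offsets $o_{p,j}\in\{0,1\}\times Z$ for its pairs $p$ and $0<j<m$.
\end{itemize}
Offsets with index $0$ or $m$ are zero. The shares whose index $j$ equals the seam of their vertex or edge are \emph{seam shares}. We omit the subscripts $v,e,p$ when they are clear.

A \emph{scenario} $\kappa$ gives each vertex one of its literals or leaves it \emph{blank}. A row of $v$ is \emph{full} if it is the live row labelled $\kappa(v)$. An edge \emph{clashes} if its endpoints get complementary literals. We now assign values to the variables, given $\omega$ and $\kappa$.

\emph{Vertices.} Let $R_j(y,z)=1$ if $z\ne\zeta_j(y)$. Suppose $z=\zeta_j(y)$. If $j<\sigma$, we say that the entry \emph{follows} the row $(v,y\oplus o_j)$, and it is $1$ exactly if that row is full. If $j\ge\sigma$, it is $1$ exactly if $y=o_j$. For $j\ne\sigma$ let $a_j=o_{j-1}\oplus o_j$. If $v$ has a full row $(v,y^*)$, let $a_\sigma=o_{\sigma-1}\oplus o_\sigma\oplus y^*$. Whenever $a_j$ is defined, let $b_j(y)=\zeta_{j-1}(y)\oplus\zeta_j(y\oplus a_j)$. The seam shares of a blank vertex get no value.

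\emph{Pairs.} For $p=(\rho,\rho')=((v,y),(v',y'))$, let $u=(0,\zeta_{v,0}(y))$ and $u'=(1,\zeta_{v',0}(y'))$. For $j<\sigma$, the entry $Q_j(u\oplus o_j)$ follows $\rho$ and $Q_j(u'\oplus o_j)$ follows $\rho'$. For $j\ge\sigma$, the entry $Q_j(u\oplus u'\oplus o_j)$ follows both rows. Each of these entries is $1$ exactly if no row that it follows is full. In addition $Q_j(o_j)=1$ for $j\ge\sigma$, and all other entries are $0$. Let $w_p=u$ if $\rho$ is not full, and $w_p=u'$ otherwise. Put $c_j=o_{j-1}\oplus o_j$ for $j\ne\sigma$, and $c_\sigma=o_{\sigma-1}\oplus o_\sigma\oplus w_p$.

The \emph{view} of $\kappa$ is this partial assignment with the seam shares of clashing edges removed. Define $\dep(X)$ to be the set of owners if $X$ is a seam share, the set of vertices of the live rows that $X$ follows if $X$ is an entry, and empty otherwise. For a fixed seed, whether the view assigns $X$, and to what value, depends only on the restriction of $\kappa$ to $\dep(X)$.

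The seams disappear after a change of coordinates. If $v$ has the full row $(v,y^*)$, put $f_j=y^*\oplus o_j$ for $j<\sigma$ and $f_j=o_j$ for $j\ge\sigma$. Then
\begin{equation}\label{eq:f}
f_0=y^*,\quad f_m=0,\quad a_j=f_{j-1}\oplus f_j,\quad R_j(y,z)=0\iff z=\zeta_j(y)\text{ and }y\ne f_j.
\end{equation}
For a pair, let $I_p\subseteq\{u,u'\}$ contain the elements whose row is not full. If $I_p\ne\emptyset$, put $g_j=o_j$ for $j<\sigma$ and $g_j=o_j\oplus w_p$ for $j\ge\sigma$. Then
\begin{equation}\label{eq:g}
g_0=0,\quad g_m=w_p\in I_p,\quad c_j=g_{j-1}\oplus g_j,\quad Q_j(x)=1\iff x\oplus g_j\in I_p,
\end{equation}
where the last equivalence also holds for $j=0$. It follows that \eqref{eq:vertex} holds at every non-blank vertex and that \eqref{eq:pair} holds for all pairs of non-clashing edges.

Given a total assignment $\alpha$ of $F$, let $\kappa_\alpha(v)$ be the first literal of $v$ that is true under $\alpha$, or the first literal if none is true. Let $\xi_\omega(\alpha)$ be the total assignment defined above for $\kappa_\alpha$. If an edge clashes under $\kappa_\alpha$, one of its endpoints is a clause of $F$ falsified by $\alpha$. Hence $\xi_\omega\colon F\to\lift(F)$ is a local map.

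\subsection{What a View Hides}

An \emph{object} is a vertex or an edge. Fix a scenario $\kappa$. We say that a variable $X$ \emph{hits}
\begin{itemize}[itemsep=0pt]
\item an edge, if the edge does not clash and $X$ is one of its seam shares;
\item a blank vertex, if $X$ is an entry following one of its live rows;
\item a non-blank vertex, if $X$ is one of its seam shares or an entry following its full row.
\end{itemize}
Write $\nb[B]$ for a vertex set $B$ together with its neighbours. The objects \emph{around} $v$ are the vertices in $\nb[\{v\}]$ and the edges at $v$.

\begin{lemma}\label{lem:secrets}
For every $\kappa$, the seed can be described by a \emph{public part} and one \emph{secret} per object, where the secrets are independent given the public part, so that the following holds.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item The view of any scenario $\kappa'$ is determined by the public part and the secrets of the vertices where $\kappa'$ differs from $\kappa$ and of the edges at these vertices.
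\item Let $x$ be a vertex $v$ or an edge at $v$, and let $X$ be a variable. Whether $X$ hits $x$ is determined by the public part and the secrets around $v$. If everything except the secret of $x$ is fixed, this event has probability at most $4/m$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a blank vertex, the live rows are secret and the rest is public. At a non-blank vertex, the secret consists of $\sigma$ and the mark $\zeta_0(f_0)$. The public part consists of the live rows, the $f_j$, the marks $\zeta_j(y)$ with $y\ne f_j$, and the differences $\zeta_j(f_j)\oplus\zeta_0(f_0)$.

The sets $I_p$ for $\kappa$ are then public, and so is $w_p$ whenever $I_p\ne\emptyset$. At a non-clashing edge, the seam is secret and the $g_j$ are public. At a clashing edge everything is public and the secret is trivial. For each value of a seam, the passage from offsets to $(f_j)_{0<j<m}$ or $(g_j)_{0<j<m}$ is a bijection. Hence the secrets are uniform and independent given the public part.

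For (a), consider first a vertex with $\kappa'(v)=\kappa(v)$. Its part of the view is public, by \eqref{eq:f} if it is not blank and by definition if it is. Its full row, if any, and the marks of its other rows are public as well.

The view of a pair depends on the endpoints only through $I_p$ and through whether the edge clashes. Indeed, the entries equal to $1$ are at $I_p\oplus o_j$ before the seam. From the seam on they are at $o_j$ and, if $|I_p|=2$, at $u\oplus u'\oplus o_j$. The seam share is shown only if $I_p\ne\emptyset$, and then $w_p$ is the first element of $I_p$. So the secret of an unchanged vertex is never needed. If neither endpoint of an edge has changed, its secret is not needed either, by \eqref{eq:g}.

The first claim of (b) is clear from the definitions. For the second, a given share is a seam share with probability $1/m$. At a blank vertex, a given entry can follow only one row of the vertex, which does not depend on the secret and is live with probability at most $4/m$.

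At a non-blank vertex, $R_j(y,z)$ follows the full row only if $z=\zeta_j(f_j)$. An entry $Q_j(x')$ follows it only if $x'\oplus o_j$ equals the element $u$ or $u'$ of that row, or equals $u\oplus u'$, according to the side of the edge's seam on which $j$ lies. The offsets of the pair and the mark of its other row do not depend on the secret of $v$. In each case at most one of the $m$ values of $\zeta_0(f_0)$ qualifies.
\end{proof}

\subsection{Switching}

A \emph{$k$-DNF} over $\lift(F)$ is an ordered list of \emph{terms}, which are assignments to at most $k$ variables. A partial assignment satisfies a term if it contains it. We write $\dep(T)$ for the union of $\dep(X)$ over the variables of a term $T$.

A decision tree over $F$ \emph{solves} a DNF $D$ at $\alpha$ if one of the following happens:
\begin{itemize}[itemsep=0pt]
\item it outputs a term of $D$ satisfied by $\xi_\omega(\alpha)$; or
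\item it outputs ``none,'' and every term of $D$ satisfied by $\xi_\omega(\alpha)$ contains a variable owned by a clause that $\alpha$ falsifies.
\end{itemize}

\begin{lemma}[Switching lemma]\label{lem:switch}
There is an absolute constant $C$ such that the following holds for integers $k\ge2$ and $r,t\ge1$, and for $m\ge k^C$. Let $\mathcal D$ be a set of at most $m^r$ $k$-DNFs over $\lift(F)$. With probability at least $1-2^{-t}$ over $\omega$, there is a \emph{common tree} of depth at most $Ct$ such that, for each of its leaves and each $D\in\mathcal D$, some \emph{local tree} of depth at most $Cr$ solves $D$ at all $\alpha$ reaching that leaf.
\end{lemma}

\begin{proof}
Our trees query vertices $v$ for the literal $\kappa_\alpha(v)$, at a cost of at most three variables each. A \emph{state} $\pi$ gives literals to some of the vertices.

\medskip\noindent\emph{The trees.} The procedure for $D$ from a state $\pi$ repeats the following. Let $T$ be the first term of $D$ satisfied by the view of some scenario extending $\pi$. If there is no such term, output ``none.'' Otherwise let $B=\dep(T)\setminus\dom\pi$. If $B=\emptyset$, output $T$. If not, query $\nb[B]\setminus\dom\pi$ and add the answers to $\pi$. We call this a \emph{stage} of \emph{weight} $|B|$.

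The procedure solves $D$ at every $\alpha$ with $\kappa_\alpha\supseteq\pi$. An output term is satisfied by the view of $\kappa_\alpha$, since all vertices on which it depends have been queried. If the output is ``none,'' this view satisfies no term. Any term satisfied by $\xi_\omega(\alpha)$ then contains a seam share of a clashing edge.

Let $\theta=2(\Delta+1)r$. The common tree starts with the empty state. It stops at a state $\pi$ if, for all $D\in\mathcal D$, all runs of the procedure from $\pi$ have total weight below $\theta$. These procedures are then the local trees, and they query fewer than $(\Delta+1)\theta$ vertices. Otherwise fix some $D$ and a run of weight at least $\theta$. We call this run a \emph{batch}, and its answers \emph{hypothetical}. Let $Y$ be the set of vertices it queries. The common tree queries $\nb[Y]\setminus\dom\pi$, adds the actual answers to $\pi$, and continues.

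A path whose batches have total weight $n$ queries at most $(\Delta+1)^2n$ vertices. Call $\omega$ \emph{bad} if some path has total weight at least $t$. It suffices to show that this has probability at most $2^{-t}$.

\medskip\noindent\emph{A bad seed produces many hits.} For a bad $\omega$, fix such a path and let $n\ge t$ be its weight. List the stages of its batches in order. Stage $i$ starts from a state $\pi_i$ and finds a term $T_i$ and a set $B_i$. Here $\pi_i$ consists of the actual answers before the current batch and the hypothetical answers earlier in that batch. Put $C_i=B_i$, except that $C_i=Y$ if stage $i$ ends a batch. Then $B_i\subseteq C_i$, and all of $\nb[C_i]$ has been queried before the next stage. Hence
\begin{equation}\label{eq:fresh}
B_j\cap\nb[C_i]=\emptyset\qquad\text{for all }j>i.
\end{equation}

Among the scenarios that extend $\pi_i$ and whose view satisfies $T_i$, choose one with the most blanks in $B_i$, and let $\tau_i$ be its restriction to $B_i$. A scenario $\kappa$ \emph{fits} $\omega$ if it agrees with every $\tau_i$ and gives each other vertex queried on the path the first answer it received, whether hypothetical or actual. A uniformly random scenario fits with probability at least $4^{-(\Delta+1)^2n}$.

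Suppose that $\kappa$ fits. Let $\kappa_i$ equal $\pi_i$ on its domain and $\kappa$ elsewhere. We record three facts.
\begin{enumerate}[label=(\roman*),itemsep=2pt]
\item We have $\kappa_1=\kappa$, and $\kappa_{i+1}$ differs from $\kappa_i$ only on $C_i$. By \eqref{eq:fresh}, $\kappa_i$ and $\kappa$ agree on $\nb[B_i]$.
\item $T_i$ is the first term of the current DNF satisfied by the view of $\kappa_i$. It is satisfied because $\kappa_i\supseteq\pi_i\cup\tau_i$, and no earlier term is satisfied because $\kappa_i\supseteq\pi_i$.
\item For each $v\in B_i$, some variable of $T_i$ hits $v$ or an edge at $v$.
\end{enumerate}
To prove (iii), we may work with $\kappa_i$ in place of $\kappa$, by (i). If $T_i$ contains a seam share of $v$ or of an edge at $v$, then the view assigns this share, so it is a hit. Otherwise $T_i$ contains an entry following a live row of $v$, which is a hit if $v$ is blank. Finally, suppose that $v$ is not blank and that no entry of $T_i$ follows its full row. Making $v$ blank then changes no variable of $T_i$, contrary to the choice of $\tau_i$.

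\medskip\noindent\emph{A guessing process.} Consider a process that is given $\kappa$, the public part of $\omega$, and an \emph{advice string}, and that uncovers secrets as it proceeds. It keeps a current scenario, initially $\kappa$. In each stage it does the following, and it fails if an instruction cannot be carried out.
\begin{enumerate}[itemsep=2pt]
\item It finds the first term $T$ satisfied by the current view, in a DNF named by the advice.
\item The advice names some owners of variables of $T$. For some of these vertices $v$ it makes a \emph{claim}: a specified variable of $T$ hits a specified object $x$, which is $v$ or an edge at $v$. The claims are checked one at a time. The process fails if the secret of $x$ has already been uncovered. Otherwise it uncovers all other secrets around $v$, then that of $x$, and fails if the claim is false.
\item It changes the scenario at vertices specified by the advice, and uncovers the secrets of these vertices and of the edges at them.
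\end{enumerate}
By Lemma~\ref{lem:secrets}, each step is determined by the information uncovered so far, and each claim passes with conditional probability at most $4/m$. For fixed $\kappa$, a fixed advice string with $q$ claims therefore succeeds with probability at most $(4/m)^q$.

If $\omega$ is bad and $\kappa$ fits, there is a successful advice string. In stage $i$ it names $B_i$. It makes the claims from (iii) for an independent subset of $B_i$ of size at least $|B_i|/(\Delta+1)$. It then changes $\kappa_i$ to $\kappa_{i+1}$, if there is a next stage. By (ii) the process finds $T_i$. A vertex $v$ for which a claim is made is neither equal nor adjacent to an earlier such vertex or to a changed vertex, by independence and \eqref{eq:fresh}. So the secrets of $v$ and of its edges are still covered when they are needed. In total there are at least $n/(\Delta+1)$ claims.

\medskip\noindent\emph{Counting.} This advice consists of one DNF for each of at most $n/\theta$ batches, and one record for each of the $n$ vertices $v\in\bigcup_iB_i$. A record uses one position in the term to name $v$ and another for the claim. It needs $O(1)$ further bits for the choice of owner and object, for the ends of stages and batches, and for the changes on $\nb[\{v\}]$ after the stage and after the batch. The latter cover all changes, since $Y$ is contained in the union of the sets $\nb[B_i]$ of its batch. So there are at most $O(k^2)^n\,m^{rn/\theta}$ advice strings of this form.

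Choose $\omega$ and $\kappa$ independently and uniformly, and take a union bound over these strings. The probability that $\omega$ is bad, with a chosen path of weight $n$, is at most
\[
4^{(\Delta+1)^2n}\cdot O(k^2)^n\,m^{rn/\theta}\cdot(4/m)^{n/(\Delta+1)}
=\Bigl(O(k^2)\,m^{-1/(2\Delta+2)}\Bigr)^n\le4^{-n}
\]
if $C$ is large enough. Summing over $n\ge t$ gives at most $2^{-t}$.
\end{proof}

\section{From Refutations to Strategies}\label{sec:eval}

It remains to prove parts (b) and (c) of Lemma~\ref{lem:lifting}. Fix a refutation of $F_{d+1}$ of $t$-depth $d$ and size at most $2^t$. In this section the constants in $O(\cdot)$ depend only on $d$, and $\gamma$ is chosen large compared to them.

\begin{lemma}\label{lem:eval}
Each line $\Gamma$ can be given a decision tree $\val_\Gamma$ over $\sys$, with Boolean outputs and depth $O(t)$, so that the following holds.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
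\item The tree of the empty line is the constant $0$.
\item If $\val_\Gamma(\alpha)=0$, then $O(t)$ queries to $\alpha$ find a nogood or a $0$-branch of $\val_{\Gamma'}$ for a premise $\Gamma'$ of $\Gamma$.
\item Suppose that the space is at most $m^r$, where $r\le t$. Then each memory $M_i$ has a common tree of depth $O(t)$ and, for each leaf and each $\Gamma\in M_i$, a local tree of depth $O(r)$ with Boolean outputs. If $\alpha$ reaches the leaf and the local tree disagrees with $\val_\Gamma$ at $\alpha$, then $O(t)$ queries find a nogood.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider all subformulas in the refutation and their negations, and let the \emph{level} of each be its $t$-depth. Treat every line as a separate disjunction of level $d+1$. An \emph{evaluation} up to level $i$ over a constraint system gives each $\varphi$ of level at most $i$ a decision tree $\val_\varphi$ of depth $O(t)$, with $\val_{\neg\varphi}=1-\val_\varphi$. We call $\varphi$ true or false according to $\val_\varphi$, and require that $O(t)$ queries suffice for each of these tasks:
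\begin{enumerate}[label=(E\arabic*),itemsep=0pt]
\item Given a true disjunction, find a true disjunct.
\item Given a false disjunction and a true disjunct of it, find a nogood.
\item Given a clause of $F_{d+1}$ whose literals are all false, find a nogood.
\end{enumerate}
Composing with a local map preserves these properties, at the cost of a constant factor in the depths. Ordinary truth is an evaluation up to level $0$ over $F_{d+1}$.

Suppose we have an evaluation up to level $i-1$ over $F_{d+2-i}$. By Lemma~\ref{lem:cnf}(c), we also have one over $\lift(F_{d+1-i})$. For each disjunction $\varphi$ of level $i$, let $D_\varphi$ list the $1$-branches of the trees of its disjuncts. This is a $k$-DNF with $k=O(t)$, so $m\ge k^C$.

Apply Lemma~\ref{lem:switch}, with $t+3$ in place of $t$, to each singleton $\{D_\varphi\}$. For part (c), when $i=d+1$, apply it also to each set $\{D_\Gamma:\Gamma\in M_j\}$. There are fewer than $2^{t+3}$ applications, so one seed $\omega$ works for all of them. Compose the old trees with $\xi_\omega$. Each $D_\varphi$ is solved everywhere by a tree of depth $O(t)$, and we let $\val_\varphi$ be $1$ exactly when this tree outputs a term. Conjunctions are evaluated through their negations.

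An output term is a $1$-branch of a disjunct and is satisfied, which gives (E1). For (E2), follow the tree of the true disjunct on $\xi_\omega(\alpha)$. Its branch is a satisfied term of $D_\varphi$, although the output was ``none.'' Querying the owners of its variables therefore finds a falsified clause. We thus have an evaluation up to level $i$ over $F_{d+1-i}$. After $d+1$ steps and a last use of Lemma~\ref{lem:cnf}(c), we have an evaluation of all formulas and lines over $\sys$.

Part (a) holds because the DNF of the empty line has no terms. For (c), let a local tree output $1$ when it finds a term. The local tree and $\val_\Gamma$ come from trees that solve the same DNF. If they disagree, one gives a satisfied term and the other outputs ``none,'' and we find a nogood as for (E2).

For (b), suppose $\Gamma$ is false. By (E2) we are done as soon as we find a true member of $\Gamma$. An axiom $\{\varphi,\neg\varphi\}$ has a true member, and for a clause of $F_{d+1}$ either there is one or (E3) applies. In the other cases we select a premise.
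\begin{itemize}[itemsep=0pt]
\item For weakening and $\vee$-introduction, take the only premise.
\item For a cut, take the premise whose cut formula is false.
\item For the introduction of $\bigwedge\Phi$, we may assume that this formula is false. By (E1) for its negation, we find a false $\chi\in\Phi$. Take a premise whose formula $\psi_i$ is $\chi$ or has $\chi$ as a conjunct. Either $\psi_i$ is false, or (E2) for $\neg\psi_i$ finds a nogood.
\end{itemize}
Evaluate the selected premise. If it is false, we are done. Otherwise (E1) gives a true member of it. This is either a member of $\Gamma$, or a part of a disjunction $\bigvee\Phi\in\Gamma$ being introduced. In the latter case, at most one more use of (E1) gives a true member of $\Phi$. Then $\bigvee\Phi$ is true or (E2) applies to it. Altogether we have run a constant number of trees.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lifting}(b)]
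Player~1 walks through the refutation, starting from the empty line and always holding a $0$-branch of the tree of the current line. By Lemma~\ref{lem:eval}(b), within $O(t)$ rounds he either wins or obtains such a branch for a premise. In the second case he forgets everything else and moves to that premise. He uses $O(t)$ pebbles and visits at most $h+1$ lines.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lifting}(c)]
Suppose that $\mu$ is a $(\gamma r,n)$-measure with $n=\gamma^2t^2$. To \emph{run} a tree from a partial assignment means to extend the assignment by answering new queries according to (M2). While the measure is below $n$, each query raises it by at most $2$, and no nogood is found.

We maintain indices $i<j$ and a partial assignment $\beta$ such that:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $\beta$ contains a $0$-branch of $\val_\Gamma$ for some $\Gamma\in M_j$;
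\item no extension of $\beta$ of measure at most $n/2$ contains a $0$-branch of $\val_\Gamma$ for any $\Gamma\in M_i$.
\end{enumerate}
Initially $\beta=\emptyset$, $i=0$, and $j$ is the index of the last line. Both conditions persist when $\beta$ grows.

While $j>i+1$, let $l=\lfloor(i+j)/2\rfloor$. Run the common tree of $M_l$ from $\beta$, and replace the result by the assignment $\beta^+$ from (M3). Consider the local trees at the leaf reached. They have depth at most $\gamma r$.

Suppose first that the local tree of some $\Gamma\in M_l$ has a $0$-branch whose union with $\beta^+$ is an assignment of finite measure. Add this branch, which raises the measure by at most $2\gamma r$, and run $\val_\Gamma$. The output is $0$, since otherwise Lemma~\ref{lem:eval}(c) would let us run into a nogood. We take the resulting assignment as $\beta$ and set $j=l$.

Otherwise we set $\beta=\beta^+$ and $i=l$. To check (ii), suppose that an extension of measure at most $n/2$ contains a $0$-branch of $\val_\Gamma$ with $\Gamma\in M_l$. Run the local tree of $\Gamma$ from it. The measure stays finite, so by monotonicity and the case assumption the output is $1$. Again Lemma~\ref{lem:eval}(c) leads to a nogood, which is impossible.

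There are at most $t$ iterations, and each raises $\mu(\beta)$ by $O(t)+2\gamma r$. Since $r\le t$, we have $\mu(\beta)\le n/4$ throughout if $\gamma$ is large, and all the runs above are legitimate.

In the end $j=i+1$. By (ii), the line in (i) is not in $M_i$. So it is line $j$, and its premises lie in $M_i$. Run the tree from Lemma~\ref{lem:eval}(b). We obtain an extension of $\beta$ of measure at most $n/2$ that contains a nogood or a $0$-branch for a premise. The first contradicts (M1) and the second contradicts (ii).
\end{proof}

\section{Concluding Remarks}\label{sec:conclusion}

We have shown that in every fixed depth, short Frege refutations of $3$-CNF formulas may need height or space far beyond the size of the formula, and that only an exponential increase in size can avoid this. For height the bound is nearly the size of the short refutation itself. For space we obtain only a fixed power of that size, and it would be interesting to reach the exponent $1-\varepsilon$ here as well.

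Our formulas depend on $d$. For height this is unavoidable, since proofs can be balanced in a higher depth. When space is measured in symbols we know of no such obstacle. Is there a single family with short refutations that exhibits a supercritical trade-off between size and total space in all constant depths?

Finally, the lifting lemma relies on the fact that short terms cannot evaluate long XORs. We do not know whether similar trade-offs hold for bounded-depth Frege with parity connectives.

\end{document}
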